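\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\FF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\St}{\mathrm{St}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\str}{str}

\title[Simplicial volume of convex projective manifolds]{Simplicial volume and bounded cohomology of convex projective manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bucher, Francaviglia and Rago asked whether a closed convex projective manifold with indecomposable universal cover has positive simplicial volume. We prove that it does, in every dimension at least two, and that the same holds in the presence of generalized cusps. Adapting a splitting used by Franceschini for relatively hyperbolic groups, we cut every projective simplex into a part of uniformly bounded volume and a part contained in horoballs. No hyperbolicity is assumed. We also characterize the Hilbert geometries whose simplices have bounded volume.
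\end{abstract}

\maketitle

\section{Introduction}

The classical way to show that a manifold has positive simplicial volume is to straighten its simplices and bound their volume (\cite{Gro}). Mineyev carried out a combinatorial version of this procedure for hyperbolic groups, and deduced that their comparison maps from bounded to ordinary cohomology are onto in degrees at least two (\cite{Min}). This was extended to relatively hyperbolic pairs by Mineyev and Yaman (\cite{MY}). Building on \cite{GM}, Franceschini gave a second proof of the extension (\cite{Fra}). Its central step is a splitting $\psi=z+w$ of an equivariant chain map. The summand $z$ is uniformly bounded. The summand $w$ may be arbitrarily large, but it lies in horoballs, where relative cochains vanish.

Here we establish such a splitting in convex projective geometry. A non-empty open set $\Omega\subset\R P^n$ is \emph{properly convex} if it is convex and bounded in some affine chart. It is \emph{decomposable} if the convex cone over it is the direct sum of two non-zero cones. A \emph{convex projective manifold} is a quotient $M=\Omega/\Gamma$, where $\Gamma$ is a discrete torsion-free subgroup of the group $\Aut(\Omega)$ of projective automorphisms of $\Omega$. Bucher, Francaviglia and Rago bounded the Euler characteristic of a closed convex projective manifold in terms of its simplicial volume $\|M\|$, and asked whether $\|M\|>0$ whenever $\Omega$ is indecomposable (\cite[Question 1.4]{BFR}). Our main result answers this question (generalized cusps are defined in the Addendum).

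\begin{theorem}\label{main}
Let $M=\Omega/\Gamma$ be an oriented convex projective manifold of dimension $n\ge2$.
\begin{enumerate}
\item[(a)] Suppose that $\Omega$ is indecomposable. If $M$ is closed, then $\|M\|>0$. More generally, if $M$ is the union of a compact manifold $M_0$ and finitely many generalized cusps, then $\|M_0,\partial M_0\|>0$.
\item[(b)] Conversely, if $M$ is closed and $\Omega$ is decomposable, then $\|M\|=0$.
\end{enumerate}
\end{theorem}

Part (b) is an easy consequence of a theorem of Yano. For closed manifolds, several cases of (a) were known. If $\Omega$ is strictly convex, then $\Gamma$ is hyperbolic (\cite{Ben1}) and Mineyev's theorem applies. If $\Gamma$ is hyperbolic relative to proper subgroups, one can use \cite{MY} or \cite{Fra}. Dimension three is covered by Benoist's structure theorem (\cite{Ben4}), and the locally symmetric case by Lafont--Schmidt and Bucher (\cite{LS}, \cite{Buc}). In the remaining cases $\Gamma$ is acylindrically hyperbolic (\cite{Isl}, \cite{Zim}). This does not suffice, since graph manifolds may have acylindrically hyperbolic fundamental group and have zero simplicial volume. Our proof uses none of these structural results.

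We derive (a) from a statement that holds in every degree. A \emph{section} of $\Omega$ is a non-empty intersection of $\Omega$ with a projective subspace. A \emph{thick--thin decomposition} (Definition \ref{thickthin}) consists of a convex set $X\subseteq\Omega$ and a family $\HH$ of horoballs, whose complement $N$ in $X$ is cocompact. The basic example is a cocompact action on $\Omega$, with $X=N=\Omega$ and $\HH=\emptyset$.

\begin{theorem}\label{split}
Let $\Gamma<\Aut(\Omega)$ be a discrete group with a thick--thin decomposition $(X,\HH)$, with thick part $N$ and peripheral family $\Gamma'$. Let $2\le k\le n$, and suppose that no $k$--dimensional section of $\Omega$ meeting $N$ is decomposable. Then:
\begin{enumerate}
\item the Hilbert $k$--volume of $\Delta\cap N$ is uniformly bounded, as $\Delta$ ranges over the projective $k$--simplices in $X$;
\item the comparison map $H^k_b(\Gamma,\Gamma';V)\to H^k(\Gamma,\Gamma';V)$ is onto for all bounded $\Gamma$--modules $V$.
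\end{enumerate}
\end{theorem}

Even for symmetric spaces, statement (1) was known only in special cases. Savage proposed it for top-dimensional simplices in $\mathrm{SL}_m(\R)/\mathrm{SO}(m)$ (\cite{Sav}). Bucher found a gap in his argument and proved the case $m=3$ (\cite{Buc}; see also \cite[Section 3.3]{BF}). For triangles, Colbois, Vernicos and Verovic showed that bounded area is equivalent to Gromov hyperbolicity (\cite{CVV}).

From \cite{Fra} we take the splitting into a bounded part and a part lying in horoballs, and the homological argument that leads from (1) to (2). The bound itself needs a new proof, because our simplices need not be close to trees. We measure how thick a simplex is at each of its points, and show that the locus in $N$ where the thickness is at least $\eps$ has size polynomial in $\log(1/\eps)$. The reason is that a certain ratio of volumes is monotone along lines joining opposite faces of the simplex, and can be constant only when the section is decomposable. This rigidity is in the spirit of Benz\'ecri's work on conical faces (\cite{Bz}).

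Sections \ref{prel} and \ref{horo} contain the definitions. The volume inequality is proved in Section \ref{ineq}, and Theorems \ref{split} and \ref{main} (a) in Section \ref{parta}. In Section \ref{appl} we characterize the Hilbert geometries whose $k$--simplices have bounded volume, and we prove Savage's estimate for all $m$. Section \ref{partb} proves Theorem \ref{main} (b). The Addendum checks that generalized cusps satisfy our axioms for horoballs.

\section{Preliminaries}\label{prel}

\subsection{Bounded cohomology of pairs}

We use the conventions of \cite{MY} and \cite{Fra}. A \textbf{bounded $\Gamma$--module} is a real normed space on which $\Gamma$ acts by uniformly bounded linear maps. For a set $Y$, let $C_*(Y)$ be the complex with basis $Y^{j+1}$ in degree $j$, with the usual boundary and the $\ell^1$--norm.

Given a finite family $\Gamma'=\{\Gamma_i\}_{i\in I}$ of subgroups, put $\St_*=C_*(\Gamma\times I)$. The \textbf{peripheral subcomplexes} are the complexes $C_*(\gamma\Gamma_i\times\{i\})$, and $\St'_*$ denotes their sum. The equivariant linear maps $\St_*\to V$ that vanish on $\St'_*$ form a complex with cohomology $H^*(\Gamma,\Gamma';V)$. The bounded ones give $H_b^*(\Gamma,\Gamma';V)$, and the inclusion induces the comparison map. If the family is empty, we let $I$ be a point and put $\St'_*=0$, which gives absolute cohomology.

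We need the following form of \cite[Lemma 6.1]{Fra}.

\begin{lem}\label{homological}
Let $\psi\colon\St_*\to\St_*$ be an equivariant chain map that preserves the augmentation and each peripheral subcomplex. Then $f\circ\psi$ and $f$ represent the same class in $H^*(\Gamma,\Gamma';V)$, for every relative cocycle $f$.
\end{lem}

\begin{proof}
We construct a homotopy $T$ between $\psi$ and the identity by induction on the degree. For one tuple $\sigma$ in each orbit, let $T\sigma$ be a filling of the reduced cycle $\psi\sigma-\sigma-T\partial\sigma$. If $\sigma$ lies in a peripheral subcomplex, choose the filling there. This is possible because all these complexes are acyclic. As $\Gamma$ acts freely on tuples, $T$ extends equivariantly, and it preserves $\St'_*$.
\end{proof}

The \textbf{simplicial volume} $\|M_0,\partial M_0\|$ of a compact oriented manifold is the infimum of the $\ell^1$--norms of its real relative fundamental cycles.

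\subsection{Cones and Hilbert geometry}

A \textbf{proper cone} in a finite-dimensional real vector space $E$ is a closed convex cone $C$ that has non-empty interior and contains no line. The properly convex sets are the projectivizations $\Omega=\mathbb P(\inte C)$. We identify $\Aut(\Omega)$ with the group of linear automorphisms of $C$ of determinant $\pm1$. It acts properly on $\Omega$. The cone is \textbf{decomposable} if $C=(C\cap W)+(C\cap W')$ for some splitting $E=W\oplus W'$ with $W,W'\neq0$.

Write $u\le v$ when $v-u\in C$. For $x\in\inte C$, the symmetric convex body
$$B_x=\{v\in E: -x\le v\le x\}$$
is the unit ball of a norm $\|\cdot\|_x$. We have $B_{sx}=sB_x$ for $s>0$, and $B_x\subseteq B_y$ if $x\le y$. The \textbf{Hilbert metric} is
$$d_\Omega([x],[y])=\tfrac12\log\min\{\mu/\nu:\ \nu x\le y\le\mu x,\ \nu>0\}.$$
It is a Finsler metric, whose unit ball in $T_{[x]}\Omega=E/\R x$ is the image of $B_x$ (see \cite{Nus}). Its restriction to a section $S$ is the Hilbert metric of $S$. If $\dim S=k$, the \textbf{Hilbert volume} $\vol_S$ is the density which gives every tangent unit ball the volume $\kappa_k$ of the Euclidean unit $k$--ball. A \textbf{projective $k$--simplex} in $\Omega$ is the convex hull of $k+1$ independent points of $\Omega$. Its volume is measured in the section that it spans.

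A \textbf{pointed cone} is a pair $(C,x)$, with $C$ proper and $x\in\inte C$. Pointed cones converge if their base points converge and their intersections with the unit sphere converge in the Hausdorff sense. If $(C_m,x_m)\to(C,x)$, then compact subsets of $\inte C$ eventually lie in $C_m$, and compact subsets of $E\setminus C$ eventually miss $C_m$. Hence the associated norms converge, uniformly on compact sets. By Benz\'ecri's compactness theorem (\cite{Bz}), every sequence of pointed cones of a given dimension has a subsequence that converges after applying linear isomorphisms.

\begin{dfn}
A family $\FF$ of pointed cones of a given dimension is \textbf{uniformly indecomposable} if every sequence in $\FF$ has a subsequence that converges, after applying linear isomorphisms, to an indecomposable pointed cone.
\end{dfn}

\section{Horoballs and thick--thin decompositions}\label{horo}

Closed sets, interiors and frontiers are taken in $\Omega$. Let $H\subset\Omega$ be closed and convex. A point $p\in\partial H$ is \textbf{visible} from $v\in\Omega$ if the segment $[v,p]$ misses $\inte H$.

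\begin{dfn}\label{thickthin}
Let $X\subseteq\Omega$ be non-empty, closed and convex. Let $\HH$ be a locally finite, possibly empty, family of pairwise disjoint closed convex subsets of $\Omega$ with non-empty interior, called \textbf{horoballs}. The \textbf{thick part} is
$$N=X\setminus\bigcup_{H\in\HH}\inte H.$$
The pair $(X,\HH)$ is a \textbf{thick--thin decomposition} for a discrete group $\Gamma<\Aut(\Omega)$ if it is $\Gamma$--invariant and:
\begin{enumerate}
\item $N/\Gamma$ is compact, and every horoball meets $N$;
\item there is $D$ such that, for all $v\in\Omega$ and $H\in\HH$, the set of points of $\partial H$ visible from $v$ has $d_\Omega$--diameter at most $D$.
\end{enumerate}
By (1) and local finiteness there are finitely many orbits of horoballs. We choose representatives $H_i$, $i\in I$. Their stabilizers $\Gamma_i$ form the \textbf{peripheral family} $\Gamma'$.
\end{dfn}

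The volume inequality does not involve the group. It uses only the following three conditions on $(X,\HH)$, for a given $k$ and some $D$.

\begin{enumerate}
\item[(T1)] Let $\FF$ consist of the pointed cones $(C_S,x)$, where $C_S$ is the cone over a $k$--dimensional section $S$ and $[x]\in S$ is at distance at most $1$ from a point of $S\cap N$. Then $\FF$ is uniformly indecomposable.
\item[(T2)] Condition (2) of Definition \ref{thickthin} holds.
\item[(T3)] Every ball of radius $2$ centered in $N$ meets at most $D$ horoballs.
\end{enumerate}

\begin{lem}\label{conditions}
Under the hypotheses of Theorem \ref{split}, conditions \textup{(T1)--(T3)} hold for some $D$.
\end{lem}

\begin{proof}
Condition (T2) is assumed, and (T3) follows from cocompactness and local finiteness. For (T1), take a sequence $(C\cap E_m,x_m)$ in $\FF$, with corresponding points $p_m\in N\cap\mathbb P(E_m)$. Apply elements of $\Gamma$, rescale and pass to a subsequence. We may then assume that $p_m\to p\in N$, that $x_m\to x\in\inte C$, and that $E_m\to E_\infty$ in the Grassmannian. Identify $E_m$ with $E_\infty$ by linear maps tending to the identity. Since $E_\infty$ meets $\inte C$, the pointed cones converge to $(C\cap E_\infty,x)$. The limit section contains $p$, so it is indecomposable.
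\end{proof}

\section{Volume inequalities for projective simplices}\label{ineq}

The aim of this section is the following estimate.

\begin{theorem}\label{volume}
Suppose that $(X,\HH)$ satisfies \textup{(T1)--(T3)} for some $k\ge2$. Then there is a constant $A$ such that $\vol_S(\Delta\cap N)\le A$ for every projective $k$--simplex $\Delta\subseteq X$, where $S$ is the section spanned by $\Delta$.
\end{theorem}

\subsection{A local lemma}

Let $C\subset E$ be a proper cone and let $E=W\oplus W'$, with $W,W'\ne0$. Take $x\in C\cap W$ and $y\in C\cap W'$ such that $x+y\in\inte C$. Then $x+sy\in\inte C$ for every $s>0$. Put
\begin{equation}\label{defh}
P_s=B_{x+sy}\cap W,\qquad P'_s=B_{s^{-1}x+y}\cap W',\qquad h(s)=\frac{|P_s|}{|P'_s|},
\end{equation}
where the bars denote Lebesgue measures on $W$ and $W'$. The ratios $h(s)/h(s')$ do not depend on the normalizations. As $s$ grows, $P_s$ increases and $P'_s$ decreases. Thus $h$ is non-decreasing.

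\begin{lem}[Local lemma]\label{local}
Let $\FF$ be uniformly indecomposable. There are constants $R,\lambda>1$, depending only on $\FF$, such that, for all data as above and all $s>0$,
$$(C,x+sy)\in\FF\quad\Longrightarrow\quad h(Rs)\ge\lambda\,h(s/R).$$
\end{lem}

\begin{proof}
Replacing $y$ by $sy$ turns $h(u)$ into a constant multiple of $h(su)$, so it suffices to treat $s=1$. Suppose that the statement fails. Then there are data $C_m,W_m,W'_m,x_m,y_m$ such that $(C_m,x_m+y_m)\in\FF$ and
\begin{equation}\label{nogain}
h_m(m)<(1+1/m)\,h_m(1/m).
\end{equation}
After passing to a subsequence and applying linear isomorphisms, the pointed cones $(C_m,x_m+y_m)$ converge to a pointed cone whose underlying cone $C\subset E$ is indecomposable. The vectors $x_m,y_m$ lie in $B_{x_m+y_m}$, so they are bounded. We may therefore assume that they converge to $x,y\in C$, with $x+y\in\inte C$. We may also assume that $W_m\to W$ and $W'_m\to W'$, with constant dimensions. Then $x\in W$, $y\in W'$ and $\dim W+\dim W'=\dim E$.

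Define $P_s$, $P'_s$ and $h$ for the limit by \eqref{defh}, and compute all measures with a fixed scalar product on $E$. The norms converge, so $h_m(s)\to h(s)$ for every $s$. By \eqref{nogain}, $h$ is constant. By monotonicity, so are $|P_s|$ and $|P'_s|$. Nested convex bodies of equal volume coincide. Hence $P_s=P$ and $P'_s=P'$ are independent of $s$.

Since $B_{x+sy}=sB_{s^{-1}x+y}$, we get $P\cap W'=s(P'\cap W)$ for all $s>0$. These sets are bounded neighborhoods of $0$ in $W\cap W'$. Therefore $W\cap W'=0$, and $E=W\oplus W'$. Letting $s\to0$ in the definition of $P_s$, and $s\to\infty$ in that of $P'_s$, we also get
\begin{equation}\label{order}
-x\le w\le x\quad\text{for } w\in P,\qquad -y\le w'\le y\quad\text{for } w'\in P'.
\end{equation}

Now let $w+w'\in C$, with $w\in W$ and $w'\in W'$. We claim that $w\in C$. After rescaling we may assume that $w\in P$, and we choose $s$ with $w'\in sP'$. By \eqref{order},
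$$-sy\le-w'\le w\le x.$$
Hence $-(x+sy)\le w-x\le0$, so that $w-x\in P_s=P$. Applying \eqref{order} again gives $w-x\ge-x$, which proves the claim. By symmetry $w'\in C$. Thus $C$ is decomposable, a contradiction.
\end{proof}

\subsection{The thickness of a simplex}

Fix a projective $k$--simplex in $X$. From now on $\Delta$ denotes its relative interior, $S$ the section it spans, and $C$ the cone over $S$. Choose lifts of the vertices to $C$ as a basis. Then $C\subset\R^{k+1}$ contains the non-negative orthant $O$, and $\Delta=\mathbb P(\inte O)$.

The simplex is itself properly convex, with Hilbert metric
$$d_\Delta([p],[q])=\frac12\log\frac{\max_i q_i/p_i}{\min_i q_i/p_i}\ \ge\ d_\Omega([p],[q]).$$
In logarithmic coordinates, $(\Delta,d_\Delta)$ is a $k$--dimensional normed space which depends only on $k$. Its unit balls have $\vol_\Delta$--measure $\kappa_k$.

For $p\in\inte O$ we keep the notation $B_p$ for the body defined by $C$. The body defined by $O$ is the box
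$$Q_p=\prod_{i=0}^k[-p_i,p_i]\subseteq B_p.$$
The \textbf{thickness} of $\Delta$ at $[p]$ is
$$\theta(p)=\max\{\eps:\ \eps B_p\subseteq Q_p\}\in(0,1].$$
It is a continuous function on $\Delta$. We often use the same letter for a point and a lift.

Split the coordinates into two non-empty groups, which span subspaces $W$ and $W'$. If $x\in W$ and $y\in W'$ satisfy $x+y\in\inte O$, we call $\{[x+sy]:s>0\}$ an \textbf{axis} of $\Delta$. In logarithmic coordinates, the axes are the straight lines in $2^k-1$ fixed directions. The points with parameters $s$ and $s'$ are at distance $\frac12|\log(s/s')|$.

\begin{lem}\label{thickness}
Let $p,q\in\Delta$.
\begin{enumerate}
\item If $\theta(p),\theta(q)\ge\eps$, then $p$ and $q$ are joined by a path made of at most $k$ segments of axes, along which $\theta\ge\eps$.
\item If $d_\Delta(p,q)\le1$, then $\theta(q)\ge e^{-2}\theta(p)$.
\item If $\theta(p),\theta(q)\ge\eps$, then $d_\Delta(p,q)\le d_\Omega(p,q)+\log(1/\eps)$.
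\item On $\Delta$ we have $d\vol_S\le(2k+1)\,\theta\;d\vol_\Delta$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We use the tropical segment from $p$ to $q$ (see \cite{DS}). Order the coordinates so that the ratios $r_i=q_i/p_i$ satisfy $r_0\le\dots\le r_k$. For $r_0\le s\le r_k$, let $u(s)$ be the coordinatewise minimum of $q$ and $sp$. Then $u(r_0)=r_0p$ and $u(r_k)=q$. For $r_j\le s\le r_{j+1}$, the point
$$u(s)=(q_0,\dots,q_j,sp_{j+1},\dots,sp_k)$$
moves along an axis. Moreover,
$$\eps B_{u(s)}\subseteq\eps B_q\cap\eps B_{sp}\subseteq Q_q\cap Q_{sp}=Q_{u(s)}.$$

(2) Choose lifts with $e^{-1}p_i\le q_i\le ep_i$ for all $i$. Then
$$\theta(p)B_q\subseteq e\,\theta(p)B_p\subseteq eQ_p\subseteq e^2Q_q.$$

(3) Put $d=d_\Omega(p,q)$, and choose lifts with $e^{-d}p\le q\le e^dp$ in the order of $C$. Then $q\in e^dB_p\subseteq e^d\eps^{-1}Q_p$, so $q_i\le e^d\eps^{-1}p_i$ for all $i$. The same holds with $p$ and $q$ exchanged, and the claim follows.

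(4) Let $\bar Q\subseteq\bar B$ be the images of $Q_p$ and $B_p$ in $\R^{k+1}/\R p$. The density of $\vol_S$ with respect to $\vol_\Delta$ at $p$ is $|\bar Q|/|\bar B|\le1$. We may thus assume that $\theta=\theta(p)<1/(2k+1)$.

Let $\|\cdot\|_Q$ be the norm with unit ball $Q_p$, and take $v\in B_p$ with $\|v\|_Q=1/\theta$. For every $\mu\in\R$,
$$\|v-\mu p\|_Q\ge\|v-\mu p\|_p\ge|\mu|-1,\qquad \|v-\mu p\|_Q\ge1/\theta-|\mu|.$$
Hence the image $\bar v\in\bar B$ has $\bar Q$--norm $t\ge(1/\theta-1)/2$. Choose a scalar product for which $\bar v$ is a unit vector, and let $\pi$ be the orthogonal projection along $\bar v$. The chords of $\bar Q$ parallel to $\bar v$ have length at most $2/t$, so $|\bar Q|\le(2/t)|\pi\bar Q|$. The length of the corresponding chords of $\bar B$ is a concave function on $\pi\bar B$ which is at least $2$ at the origin, so $|\bar B|\ge(2/k)|\pi\bar B|$. Therefore
\[
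\frac{|\bar Q|}{|\bar B|}\le\frac kt\le\frac{2k\theta}{1-\theta}\le(2k+1)\theta.\qedhere
\]
\end{proof}

\subsection{Covering the thick locus}

For $0<\eps\le1$ put
$$Z_\eps=\{p\in\Delta\cap N:\ \theta(p)\ge\eps\},\qquad L=1+\log(1/\eps).$$
In this subsection, a \emph{unit ball} is a closed ball of radius $1$ for $d_\Delta$. The constants $A_1$ and $A_2$ depend only on $k$, $D$ and the family $\FF$ of (T1). In particular, they are independent of $\Delta$ and $\eps$.

\begin{lem}\label{tube}
For every axis $\ell$, the points of $Z_\eps$ at $d_\Delta$--distance at most $1$ from $\ell$ can be covered by $A_1L$ unit balls.
\end{lem}

\begin{proof}
Write $\ell=\{[x+sy]\}$, and let $h$ be the function \eqref{defh} for the corresponding coordinate splitting. Let $J$ be the set of parameters $s$ for which $[x+sy]$ is within $d_\Delta$--distance $1$ of a point of $Z_\eps$. For $s\in J$ we have $(C,x+sy)\in\FF$. By Lemma \ref{thickness} (2), we also have
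$$Q_{x+sy}\subseteq B_{x+sy}\subseteq\eta^{-1}Q_{x+sy},\qquad\text{where }\eta=e^{-2}\eps.$$
The volumes $a=|Q_{x+sy}\cap W|$ and $a'=|s^{-1}Q_{x+sy}\cap W'|$ do not depend on $s$. Hence
\begin{equation}\label{pinch}
\eta^{\dim W'}\,\frac a{a'}\le h(s)\le\eta^{-\dim W}\,\frac a{a'}\qquad\text{for } s\in J.
\end{equation}

Let $R,\lambda$ be given by the local lemma. Suppose that $s_1<\dots<s_m$ belong to $J$, with $m\ge2$ and $s_{j+1}\ge R^2s_j$. The intervals $[s_j/R,Rs_j]$, for $1<j<m$, lie in $[s_1,s_m]$ and have disjoint interiors. The local lemma, the monotonicity of $h$ and \eqref{pinch} give
$$\lambda^{m-2}\le h(s_m)/h(s_1)\le\eta^{-(k+1)}.$$
Thus $m$ is at most a constant times $L$. Choose a maximal subset of $J$ whose elements are separated by factors of at least $R^2$. The balls of radius $1+\log R$ about the corresponding points of $\ell$ cover the set in the statement. Each of them is covered by a bounded number of unit balls.
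\end{proof}

Two points of $Z_\eps$ are \textbf{linked} if they lie on a common axis or on the frontier of a common horoball. In particular, every point is linked to itself.

\begin{lem}\label{onelink}
For every unit ball $B$, the points of $Z_\eps$ linked to some point of $B\cap Z_\eps$ can be covered by $A_2L^k$ unit balls.
\end{lem}

\begin{proof}
An axis that meets $B$ stays within distance $1$ of the parallel axis through the center of $B$. There are $2^k-1$ axes through the center, so Lemma \ref{tube} takes care of the links of the first kind.

If $B\cap Z_\eps\neq\emptyset$, then $B$ meets at most $D$ horoballs, by (T3). Let $H$ be one of them, and let $p\in\Delta\cap\partial H$. Choose a linear form $\xi$ on $\R^{n+1}$ that vanishes at $p$ and is positive on the cone over $\inte H$. Since $p$ is a positive combination of the vertices of $\Delta$, some vertex $v$ has $\xi(v)\le0$. Then $p$ is visible from $v$.

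By (T2), the set $Z_\eps\cap\partial H$ is therefore a union of $k+1$ sets of $d_\Omega$--diameter at most $D$. By Lemma \ref{thickness} (3), they have $d_\Delta$--diameter at most $D+L$. Each of them is covered by at most a constant times $L^k$ unit balls.
\end{proof}

\begin{lem}\label{chain}
Any two points of $Z_\eps$ are joined by a chain of at most $2k$ links.
\end{lem}

\begin{proof}
Join the two points by the path of Lemma \ref{thickness} (1). On each of its segments that meets the closed set $N$, mark the first and the last point in $N$. We obtain an ordered list of at most $2k$ points of $Z_\eps$, which starts and ends with the given points.

Two consecutive marked points may lie on the same segment, and then they are linked. Otherwise, the open subpath between them lies in $X\setminus N$. Being connected, it lies in the interior of a single horoball $H$. Its endpoints belong to $\partial H$, so again they are linked.
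\end{proof}

\begin{proof}[Proof of Theorem \ref{volume}]
By Lemmas \ref{onelink} and \ref{chain}, the set $Z_\eps$ is covered by $(A_2L^k)^{2k}$ unit balls. Lemma \ref{thickness} (4) now gives
\begin{align*}
\vol_S(\Delta\cap N)&\le(2k+1)\int_{\Delta\cap N}\theta\;d\vol_\Delta=(2k+1)\int_0^1\vol_\Delta(Z_\eps)\,d\eps\\
&\le(2k+1)\,\kappa_k\,A_2^{2k}\int_0^1\bigl(1+\log(1/\eps)\bigr)^{2k^2}d\eps .
\end{align*}
The last expression is finite and independent of $\Delta$.
\end{proof}

\section{Proof of Theorem \ref{split} and of part (a) of Theorem \ref{main}}\label{parta}

Statement (1) of Theorem \ref{split} follows from Lemma \ref{conditions} and Theorem \ref{volume}.

Let $C\subset\R^{n+1}$ again denote the cone over $\Omega$. Every $p\in\Omega$ has a unique lift $\tilde p\in\inte C$ with $|B_{\tilde p}|=1$. This lift is continuous and $\Aut(\Omega)$--equivariant. The \textbf{straight simplex} with vertices $p_0,\dots,p_j$ is the smooth map
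$$(t_0,\dots,t_j)\longmapsto[t_0\tilde p_0+\dots+t_j\tilde p_j]$$
defined on the standard simplex. Straight simplices are equivariant and compatible with faces. If the vertices are independent, the map is a diffeomorphism onto their convex hull. Otherwise its rank is everywhere less than $j$, so it pulls back every $j$--form to zero.

\begin{proof}[Proof of Theorem \ref{split} (2)]
We first construct a partition of unity adapted to the horoballs. The space $\Omega/\Gamma$ is locally compact, Hausdorff and $\sigma$--compact. Hence there are smooth compactly supported functions $b_m\ge0$ on $\Omega$ with the following properties: the sets $\{b_m>0\}$ project to a cover of $\Omega/\Gamma$, the supports project to a locally finite family, and each support meets at most one horoball. After translating $b_m$ by an element of $\Gamma$, we can choose $i(m)\in I$ so that its support meets no horoball other than $H_{i(m)}$.

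Put $\rho_i=\sum_{i(m)=i}b_m$. Since the action is proper, the functions $\rho_i\circ\gamma^{-1}$ have locally finite supports. Dividing them by their sum, we obtain a smooth equivariant partition of unity $\{\chi_a\}_{a\in\Gamma\times I}$ such that
\begin{equation}\label{support}
\operatorname{supp}\chi_a\cap\gamma H_i\neq\emptyset\quad\Longrightarrow\quad a\in\gamma\Gamma_i\times\{i\}.
\end{equation}
For $\tau=(a_0,\dots,a_j)$ put $\omega_\tau=\chi_{a_0}\,d\chi_{a_1}\wedge\dots\wedge d\chi_{a_j}$.

Choose base points $o_i\in H_i\cap X$, or any base point in $X$ if $\HH$ is empty. For a tuple $\sigma=((\gamma_0,i_0),\dots,(\gamma_j,i_j))$, let $\str\sigma$ be the straight simplex with vertices $\gamma_0o_{i_0},\dots,\gamma_jo_{i_j}$. Define
$$\psi(\sigma)=\sum_{\tau\in(\Gamma\times I)^{j+1}}\Bigl(\int_{\str\sigma}\omega_\tau\Bigr)\tau.$$
The sum is finite, and $\psi$ is equivariant and preserves the augmentation. From $\sum_a\chi_a=1$ and $\sum_ad\chi_a=0$ we get, for every real cochain $c$,
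$$d\sum_\tau c(\tau)\,\omega_\tau=\sum_{\tau'}c(\partial\tau')\,\omega_{\tau'}.$$
By Stokes' theorem, $\psi$ is a chain map. It preserves each peripheral subcomplex, by \eqref{support} and the convexity of the horoballs.

In degree $k$, split the domain of each integral into the preimage of $N$ and its complement. This gives a decomposition
$$\psi(\sigma)=z(\sigma)+w(\sigma).$$
The complement is mapped into the horoballs, so $w(\sigma)\in\St'_k$ by \eqref{support}.

Only finitely many of the supports of the $\chi_a$ meet a given compact set, and $N/\Gamma$ is compact. Hence all the chains $z(\sigma)$ are supported on a fixed finite set of orbits of tuples. Moreover, the $k$--density $\sum_\tau|\omega_\tau|$ is continuous and $\Gamma$--invariant. On tangent $k$--planes based in $N$, it is therefore at most a constant times the Hilbert $k$--volume. By statement (1), the norms $\|z(\sigma)\|$ are uniformly bounded.

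Let $f$ be a relative $k$--cocycle with values in a bounded module $V$. Since $f$ vanishes on $\St'_k$, we have $f\circ\psi=f\circ z$. An equivariant cochain is bounded on any finite set of orbits, so $f\circ z$ is bounded. By Lemma \ref{homological}, it represents the class of $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (a)]
If $M$ is closed, put $M_0=M$. Let $X=\Omega$, and let $\HH$ consist of the components of the preimages of the cusps. By Proposition \ref{cusps} this is a thick--thin decomposition, and $N$ is the preimage of $M_0$. The only $n$--dimensional section is $\Omega$ itself, so Theorem \ref{split} applies with $k=n$.

Choose a smooth $n$--form $\omega$ on $M$ that is supported in the interior of $M_0$ and has integral $1$. Its lift to $\Omega$ vanishes outside $N$ and is bounded by a multiple of $\vol_\Omega$. By Theorem \ref{split} (1), there is $A'>0$ such that $|\int_\sigma\omega|\le A'$ for every straight $n$--simplex $\sigma$.

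We straighten a singular simplex of $M$ by lifting it to $\Omega$, taking the straight simplex with the same vertices, and projecting back. Linear interpolation of the lifts to $C$ gives a homotopy from each simplex to its straightening, compatible with faces. Since horoballs are convex, a simplex in $\partial M_0$ stays in a cusp throughout this homotopy.

Let $c=\sum_j\lambda_j\sigma_j$ be a relative fundamental cycle of $M_0$. Its straightening is a smooth cycle of the pair $(M,M\setminus\inte M_0)$, homologous to $c$. The form $\omega$ vanishes on the cusps, so
$$1=\sum_j\lambda_j\int_{\str\sigma_j}\omega\le A'\sum_j|\lambda_j|.$$
Hence $\|M_0,\partial M_0\|\ge1/A'$.
\end{proof}

\begin{rem}
The constants in the local lemma come from a compactness argument and depend on $\Omega$. We do not obtain a lower bound for $\|M\|$ in terms of the dimension alone.
\end{rem}

\section{Applications}\label{appl}

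Our first application concerns arbitrary Hilbert geometries. It extends the study of triangles in \cite{CVV} to simplices of every dimension.

\begin{theorem}\label{hilbert}
Let $\Omega\subset\R P^n$ be properly convex, and let $2\le k\le n$. The projective $k$--simplices of $\Omega$ have uniformly bounded Hilbert volume if and only if no sequence of $k$--dimensional sections of $\Omega$ converges, after applying projective maps, to a decomposable properly convex subset of $\R P^k$.
\end{theorem}

\begin{proof}
Suppose that there is no such sequence, and put $X=N=\Omega$ and $\HH=\emptyset$. Condition (T1) follows from Benz\'ecri's theorem, while (T2) and (T3) are vacuous. Thus Theorem \ref{volume} applies.

Conversely, suppose that projective images $S_m$ of sections converge to $S=\mathbb P(\inte(C_1\oplus C_2))$. Choose simplicial cones $O_i\subseteq C_i$ with $\dim O_i=\dim C_i$. The automorphism $(w,w')\mapsto(w,2w')$ of $S$ generates an infinite group, which acts freely and properly on the open simplex $\mathbb P(\inte(O_1\oplus O_2))$. This simplex therefore has infinite volume. So $S$ contains compact simplices $\Delta$ of arbitrarily large volume. Each such $\Delta$ lies in $S_m$ for large $m$, and $\liminf\vol_{S_m}(\Delta)\ge\vol_S(\Delta)$ by Fatou's lemma.
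\end{proof}

The second application concerns the projectivization $\Omega_m$ of the cone of positive definite quadratic forms on $\R^m$, $m\ge2$. This is a model of $\mathrm{SL}_m(\R)/\mathrm{SO}(m)$, of dimension $m(m+1)/2-1$. By homogeneity, its Hilbert metric is bilipschitz equivalent to its Riemannian metric.

\begin{cor}\label{savage}
If $m(m-1)/2<k\le\dim\Omega_m$, then the projective $k$--simplices of $\Omega_m$ have uniformly bounded volume. For every cocompact lattice $\Gamma<\mathrm{PSL}_m(\R)$ and every bounded $\Gamma$--module $V$, the map $H^k_b(\Gamma;V)\to H^k(\Gamma;V)$ is onto in these degrees.
\end{cor}

\begin{proof}
Cocompact lattices exist. By Theorem \ref{split}, it thus suffices to show that decomposable sections have dimension at most $m(m-1)/2$.

Let $C_1\oplus C_2\subset E_1\oplus E_2$ be the cone over such a section. Take $x_i$ in the interior of $C_i$ in $E_i$, and let $K_i\subseteq\R^m$ be its kernel, of dimension $m_i$. The form $x_1+x_2$ is positive definite, so $m_1+m_2\le m$.

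Suppose that $u\in E_1$ restricts to zero on $K_2$. For every $t\in\R$, the form $x_1+tu$ is positive definite on $K_2$. Hence $x_1+tu+sx_2$ is positive definite for large $s$, which implies $x_1+tu\in C_1$. Since $C_1$ contains no line, $u=0$. Therefore $\dim E_1\le m_2(m_2+1)/2$, and in particular $m_2\ge1$. By symmetry, $\dim E_2\le m_1(m_1+1)/2$ and $m_1\ge1$. We conclude that $\dim E_1+\dim E_2\le m(m-1)/2+1$.
\end{proof}

In top degree, Corollary \ref{savage} is the estimate proposed by Savage. For barycentric simplices, volume bounds were obtained in \cite{LW} and \cite{Wan}. They cover the range $m\ge5$, $k\ge m(m-1)/2+2$.

Finally, Theorem \ref{main} and the general properties of simplicial volume proved in \cite{Gro} give the following.

\begin{cor}
Let $M$ be a closed oriented convex projective manifold of dimension $n\ge2$ with indecomposable universal cover. Then $M$ has positive minimal volume and positive minimal volume entropy. Moreover, for every closed oriented $n$--manifold $M'$, only finitely many integers occur as degrees of maps $M'\to M$.
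\end{cor}

\section{Proof of part (b) of Theorem \ref{main}}\label{partb}

Suppose that the cone over $\Omega$ splits as $C=C_1\oplus C_2$. Every extremal ray of $C$ lies in $C_1$ or in $C_2$. Fix a basis of $\R^{n+1}$ consisting of extremal vectors of $C$. Then $C_i$ spans the same subspace as the basis vectors it contains. So $C$ has only finitely many splittings, and a finite-index subgroup $\Gamma_0<\Gamma$ preserves both $C_1$ and $C_2$.

The automorphisms $(w,w')\mapsto(w,e^sw')$ of $\Omega$ commute with $\Gamma_0$, and induce a non-trivial flow on the closed manifold $\Omega/\Gamma_0$. Since $\Aut(\Omega)$ acts properly, it preserves a smooth Riemannian metric, and the flow is isometric for the induced metric. Its closure in the compact isometry group of $\Omega/\Gamma_0$ is a torus of positive dimension. Hence $\Omega/\Gamma_0$ carries a non-trivial smooth circle action.

By Yano's theorem (\cite{Yan}), a closed oriented manifold with such an action has zero simplicial volume. Simplicial volume is multiplicative under finite covers, so $\|M\|=0$. \qed

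\section{Addendum: generalized cusps}\label{addendum}

Generalized cusps were introduced by Cooper, Long and Tillmann (\cite{CLT}) and classified by Ballas, Cooper and Leitner (\cite{BCL}). We recall the resulting models. Fix $0\le t\le n$ and $\mu_1,\dots,\mu_t>0$. On $U=(0,\infty)^t\times\R^{n-t}\subseteq\R^n$ consider the convex function
$$\beta(x)=\begin{cases}
-\sum_{i\le t}\mu_i\log x_i+\frac12\sum_{t<i<n}x_i^2-x_n&\text{if }t<n,\\[2pt]
-\sum_{i\le n}\mu_i\log x_i&\text{if }t=n.
\end{cases}$$
It is invariant under a group $G\cong\R^{n-1}$ of affine maps. If $t<n$, the group $G$ rescales $x_i$ for $i\le t$, translates $x_i$ for $t<i<n$, and corrects $x_n$ so as to preserve $\beta$. If $t=n$, it consists of the maps $x_i\mapsto e^{\tau_i}x_i$ with $\sum\mu_i\tau_i=0$. In both cases $G$ acts freely and properly on $U$, and its orbits are the level sets of $\beta$.

The sets $U_c=\{\beta\le c\}$ are closed and convex in $\R^n$. They have a common recession cone, spanned by $e_1,\dots,e_t,e_n$. Thus the closure of $U_c$ in $\R P^n$ is $U_c\cup\Sigma$, where $\Sigma$ is a simplex at infinity which does not depend on $c$.

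We call a closed subset of $M=\Omega/\Gamma$ a \textbf{generalized cusp} if it is connected and each component $H$ of its preimage is, in a suitable affine chart, a set $U_0$ whose stabilizer in $\Gamma$ contains a lattice $\Lambda<G$ with finite index. By \cite{BCL}, every generalized cusp in the sense of \cite{CLT} takes this form after shrinking. In Theorem \ref{main}, the cusps are pairwise disjoint and are attached to $M_0$ along $\partial M_0$.

\begin{lem}\label{sandwich}
If $n\ge2$ and $\Omega$ is indecomposable, then $\Omega\subseteq U_c$ for some $c$.
\end{lem}

\begin{proof}
Since $H=U_0$ is closed in $\Omega$, we have $\Sigma\cap\Omega=\emptyset$. For $u\in U$, let $\ell_u$ be the ray $\{u+re_n:r\ge0\}$ if $t<n$, and the ray $\{ru:r\ge1\}$ if $t=n$. It eventually lies in $H$, and it ends at a point of $\Sigma$. The projective line containing $\ell_u$ meets $\Omega$ in an interval that avoids this endpoint. Hence $\ell_u\subset\Omega$ whenever $u\in\Omega\cap U$.

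We claim that $\beta$ is bounded above on $\Omega\cap U$. Otherwise, take $u_m\in\Omega\cap U$ with $\beta(u_m)\to\infty$. After applying elements of $\Lambda$ and passing to a subsequence, the points $\ell_{u_m}\cap\partial H$ converge to some $p\in\partial H$. If $t<n$, the closure of $\Omega$ contains the whole line $p+\R e_n$, which contradicts proper convexity.

If $t=n$, use homogeneous coordinates $(x_0,\dots,x_n)$, and let $C$ be the cone over $\Omega$ that contains $\{1\}\times H$. It contains $e_1,\dots,e_n$. Since $u_m\to0$ and $\ell_{u_m}\subset\Omega$, it also contains $e_0$. For each $i\ge1$, the elements of $G$ whose $i$--th diagonal entry is strictly the largest form a non-empty open cone, so $\Lambda$ contains such an element. Applying its normalized powers to $v\in C$ gives $v_ie_i\in C$, whence $v_i\ge0$. If some $v\in\inte C$ had $v_0<0$, then $v-v_0e_0\in\inte C$ would represent a point of $\Sigma\cap\Omega$. So $C$ is the non-negative orthant, which is decomposable. This proves the claim.

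We now have $\Omega\cap U=\Omega\cap(U_c\cup\Sigma)$ for some $c$. This set is non-empty, open and closed in $\Omega$, so it equals $\Omega$.
\end{proof}

\begin{prop}\label{cusps}
Under the hypotheses of Theorem \ref{main} \textup{(a)}, let $\HH$ consist of the components of the preimages of the cusps. Then $(\Omega,\HH)$ is a thick--thin decomposition for $\Gamma$.
\end{prop}

\begin{proof}
The members of $\HH$ are convex. They are the lifts of finitely many disjoint closed submanifolds with boundary, so they form a locally finite disjoint family, and condition (1) of Definition \ref{thickthin} holds. It remains to check condition (2) for a single horoball $H=U_0$.

Take $c>0$ as in Lemma \ref{sandwich}. For $p\in\partial H$ put
$$K_p=\{v\in U_c:\ d\beta_p(v-p)\ge0\}.$$
The form $d\beta_p$ is negative on $e_1,\dots,e_t,e_n$. So the closed convex set $K_p$ has no direction of recession, and it is a compact subset of $U$. We have $K_{gp}=gK_p$ for $g\in G$. Since $G$ is abelian, acts properly on $U$ and is transitive on $\partial H$, the set
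$$G_0=\{g\in G:\ gK_p\cap K_p\neq\emptyset\}$$
is compact and independent of $p$.

If $p$ is visible from $v\in\Omega\subseteq U_c$, then $v\in K_p$. So if $p$ and $gp$ are both visible from $v$, then $g\in G_0$. The function $(p,g)\mapsto d_\Omega(p,gp)$ is continuous, and descends to the compact space $(\partial H/\Lambda)\times G_0$. It is therefore bounded on $\partial H\times G_0$, as required.
\end{proof}

\begin{rem}
The part of a simplex that lies in the horoballs cannot be bounded in general. For a cusp with $t=n$, the horoball contains a translate of the positive orthant. This simplex has infinite Hilbert volume in $U$, hence also in $\Omega\subseteq U$, and it is exhausted by compact simplices.
\end{rem}

\end{document}
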